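# Lattès maps and exceptional endomorphisms of $\mathbb P^n$: a classification in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rong described the Lattès maps of $\mathbb P^2$ up to iteration. We classify the Lattès maps of $\mathbb P^n$ up to conjugacy, for all $n$ and without passing to an iterate. We then classify the larger class of exceptional endomorphisms of $\mathbb P^n$. Each is assembled from Lattès maps and from symmetric powers of power and Chebyshev maps glued along a graph. This gives simultaneous normal forms for commuting endomorphisms of $\mathbb P^n$ with multiplicatively independent degrees.

## 1. Introduction

We work over $\mathbb C$. Maps between projective spaces are nonconstant morphisms, and their degree is the algebraic degree.

An endomorphism $f$ of $\mathbb P^n$ of degree $d\ge2$ is a *Lattès map* if $f\Psi=\Psi\varphi$, where $\varphi$ is an affine self-map of an $n$-dimensional complex torus and $\Psi$ is a holomorphic map from the torus onto $\mathbb P^n$. We do not assume that $\Psi$ is Galois. Since $\Psi^*\mathcal O(1)$ is nef and big, it is ample. So the torus is an abelian variety and $\Psi$ is finite.

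An *AT-variety* is a torsor $Y\to A$ under a torus $T=(\mathbb C^*)^r$ over an abelian variety $A$. Either $A$ or $T$ may be trivial. We call $f$ *exceptional* if $f^l\Psi=\Psi\varphi$ for some $l\geq1$, where $\varphi$ is a finite surjective self-map of an AT-variety $Y$, and $\Psi$ is a finite morphism from $Y$ onto a Zariski open set $U\subset\mathbb P^n$.

This is the definition of Ji–Song–Xie [JSX], with their additional normalization of $\varphi$ dropped. It is the algebraic form of a notion of Dinh–Sibony [DS]. Lattès maps are exceptional.

### 1.1. Previous results

* On $\mathbb P^1$ the exceptional maps are the power, signed Chebyshev and Lattès maps; see Milnor [Mi].
* Rong [Ro] listed affine maps compatible with the crystallographic groups of [KTY]. He deduced that an iterate of a Lattès map of $\mathbb P^2$ either comes from a Lattès map of $\mathbb P^1$ or preserves the web of a smooth cubic.
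* Commuting pairs on $\mathbb P^2$ were listed by Dinh–Sibony [DS] and Kaufmann [Ka].
* Auffarth, Lucchini Arteche and Quezada [AL1, AL2, ALQ] classified the Galois quotients $A/G\cong\mathbb P^n$. The automorphisms of $A$ that descend are computed in [AL2, §6].
* Higher-dimensional examples include Ueda's symmetric products (see [GHK]) and the generalized Chebyshev maps of [Ve, HW]. The classification of Lattès maps for $n\ge3$ is listed as incomplete in [Li].
* Building on [DS], it is proved in [JSX, Theorem 1.5] that commuting polarized endomorphisms with multiplicatively independent degrees are exceptional. That theorem does not say which exceptional maps exist on $\mathbb P^n$.

### 1.2. Lattès maps

Let $E=\mathbb C/\Lambda$ be an elliptic curve. A *block* is one of the following pairs $(A,G)$, together with its quotient $P=A/G\cong\mathbb P^n$.

* **Type $\mathsf B_{n,m}$**, where $n\ge1$, $m\in\{2,3,4,6\}$ and $\mu_m\Lambda=\Lambda$. Here $A=E^n$, $G=\mu_m^n\rtimes S_n$ and $P=\operatorname{Sym}^n(E/\mu_m)$.
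* **Type $\mathsf A_n$**, where $n\ge2$. Here $A=\{z\in E^{n+1}:\sum z_k=0\}$, $G=S_{n+1}$, and $P$ is the linear system $|(n+1)[0]|$.
* **Type $\mathsf Q$**, where $n=2$. Here $A=\mathbb C^2/\Lambda_{\mathsf Q}$ with $\Lambda_{\mathsf Q}=\mathbb Z[\mathrm i]^2+\mathbb Z\frac{1+\mathrm i}2(1,1)$. The group $G=G(4,2,2)$ has order $16$ and is generated by $(u,v)\mapsto(-u,v),\ (v,u),\ (\mathrm iu,\mathrm iv)$.

Consider two blocks of the same type, built from $E=\mathbb C/\Lambda$ and $E'=\mathbb C/\Lambda'$ in the first two cases. Let $g(z)=az+b$ denote a nonconstant map $E\to E'$. A *block map* $P\to P'$ is a map induced by one of the following.

1. Type $\mathsf B_{n,m}$: the map $g\times\dots\times g$, with $b$ fixed by $\mu_m$. The degree is $\deg g$.
2. Type $\mathsf A_n$: the map $g\times\dots\times g$, with $(n+1)b=0$. The degree is $\deg g$.
3. Type $\mathsf B_{2,2}$: the map $(u,v)\mapsto(g(u+v),g(u-v))$, with $2b=0$. The degree is $2\deg g$.
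4. Type $\mathsf Q$: the map $z\mapsto a\,w(z)+b$, where $a\in\mathbb Z[\mathrm i]\setminus 0$, $b\in A^G$, and $w$ lies in the group generated by
$$\kappa=\begin{pmatrix}1&0\\0&\mathrm i\end{pmatrix},\qquad \rho=\frac{1+\mathrm i}2\begin{pmatrix}1&1\\1&-1\end{pmatrix}.$$
The degree is $|a|^2$.

**Theorem A.** *An endomorphism of $\mathbb P^n$ of degree $d\ge2$ is a Lattès map if and only if it is conjugate to a block self-map. For $n\ge2$, maps from different families are not conjugate, and the conjugacy classes in the four families correspond bijectively to:*

1. *conjugacy classes of Lattès maps $h$ of $\mathbb P^1$ of degree $d$, via $h\mapsto\operatorname{Sym}^nh$;*
2. *isomorphism classes of triples $(E,a,\bar b)$, with $a\in\operatorname{End}E$ of degree $d$ and $\bar b\in E[n+1]/(a-1)E[n+1]$;*
3. *(for $n=2$) isomorphism classes of pairs $(E,\pm a)$, with $a\in\operatorname{End}E$ of degree $d/2$;*
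4. *(for $n=2$) pairs consisting of a Gaussian integer of norm $d$, up to units, and a conjugacy class of $S_4$ if $d$ is odd, or of $S_3$ if $d$ is even.*

### 1.3. Exceptional maps

By a *graph* we mean a finite graph, possibly empty or disconnected, in which multiple edges, loops and *legs* (edges with only one end vertex) are allowed. Each edge has an integer length $m\ge2$, with $m\ge3$ for loops. Each leg has a length $m\ge1$.

Subdivide an edge from $v$ to $w$ into a chain of nodes $v=j_0,j_1,\dots,j_m=w$. Subdivide a leg at $v$ into a chain $v=j_0,\dots,j_m$. Let $J$ be the set of original vertices, $I$ the set of new nodes, and $K=I\sqcup J$. Each $i\in I$ has an unordered pair of neighbours $i^-,i^+$. For the tip $j_m$ of a leg we take both to be $j_{m-1}$.

Define $\psi:(\mathbb C^*)^K\to\mathbb C^K$, $y\mapsto x$, as follows. Put $x_v=y_v$ for $v\in J$. Along each chain put $t_k=y_{j_k}/y_{j_{k-1}}$ and
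$$x_{j_k}=\begin{cases}y_v\,\sigma_k(t_1,\dots,t_m)&\text{on an edge},\\ y_v\,\sigma_k(t_1+t_1^{-1},\dots,t_m+t_m^{-1})&\text{on a leg},\end{cases}$$
where $\sigma_k$ is the $k$-th elementary symmetric polynomial.

There is a unique homogeneous polynomial map $\Phi_d$ of degree $d$ with $\Phi_d(\psi(y))=\psi(y^d)$. On each chain it is given by a homogeneous lift of the $m$-th symmetric power of $z^d$, or of the Chebyshev polynomial of degree $d$. In particular $\Phi_d^{-1}(0)=0$.

A *symmetry* $\mathbb C^K\to\mathbb C^{K'}$ is a linear map $x'_j=c_jx_{\pi(j)}$. Here $\pi:K'\to K$ is a bijection preserving vertices and pairs of neighbours, and the constants $c_j\in\mathbb C^*$ satisfy $c_i^2=c_{i^-}c_{i^+}$ for $i\in I'$.

A *model* consists of a graph and $p\ge0$ blocks $(A_j,G_j)$ with quotients $P_j=\mathbb P(V_j)$. Its space is
$$V=\mathbb C^K\oplus V_1\oplus\dots\oplus V_p .$$
A *standard map* $\mathbb P(V)\to\mathbb P(V')$ of degree $d\ge1$ is the projectivization of a direct sum
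$$(\text{symmetry})\circ\Phi_d\ \oplus\ F_1\oplus\dots\oplus F_p .$$
Here $F_j:V_{\pi(j)}\to V'_j$ is a homogeneous lift of a block map of degree $d$, and $\pi$ is a bijection between the two sets of blocks.

**Theorem B.** *Let $n\ge1$ and $d\ge2$.*

1. *An endomorphism of $\mathbb P^n$ of degree $d$ is exceptional if and only if it is conjugate to a standard self-map of a model with $\dim V=n+1$.*
2. *Every conjugacy between two standard self-maps of degree $d$ is a standard map of degree one. In particular, the graph with its lengths and the blocks are conjugacy invariants.*
3. *Every endomorphism commuting with a standard self-map of degree $d$ is a standard self-map of the same model.*

**Corollary C.** *Two commuting endomorphisms of $\mathbb P^n$ with multiplicatively independent degrees $\geq2$ are simultaneously conjugate to standard self-maps of one model. Every model with $\dim V=n+1$ carries such a pair.*

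Lattès maps are the case of an empty graph and a single block. For $n=1$ the models are two isolated vertices, one vertex with a leg of length one, and one block. This is the classical list. A triangle with edges of length two gives the map
$$[x:y:z:u:v:w]\mapsto[x^2:y^2:z^2:u^2-2yz:v^2-2zx:w^2-2xy].$$

**What is new.** Theorem A extends Rong's theorem to every dimension, removes the iterate, and solves the conjugacy problem. Its proof reduces to the Galois case and then uses the classification of smooth quotients. The main new result is Theorem B, where the cover need not be compact and that classification does not apply directly. To my knowledge, no such list was known for any $n\geq3$. Only Corollary C depends on the preprint [JSX].

## 2. Uniformizations

We write $\alpha\approx\beta$ if $\alpha=c\beta$ with $c\in\mathbb C^*$.

Let $Y\to A$ be an AT-variety, and let $M$ be the character lattice of its torus $T$. Functions of weight $\chi\in M$ on $Y$ are the sections of a line bundle $L_\chi$ on $A$, and $L_{\chi+\chi'}=L_\chi\otimes L_{\chi'}$. The variety $Y$ carries a nowhere vanishing top form $\omega$. Locally it is the wedge product of the invariant top forms of $T$ and $A$.

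The following facts are standard; compare [JSX, §3].

**Lemma 1.**

(a) *A morphism $h:Y\to Y'$ of AT-varieties covers an affine map $h_A:A\to A'$ and is equivariant for a homomorphism $h_T:T\to T'$. Call $(dh_T,dh_A)$ its linear part. If $h$ is finite and surjective, then its linear part is invertible, $h$ is étale, and $h^*\omega'\approx\omega$.*

(b) *A connected finite étale cover of an AT-variety is an AT-variety.*

(c) *So is the quotient by a finite group whose elements have trivial linear part.*

*Proof.* (a) Maps from a torus to $A'$ are constant, which gives $h_A$. For each $y$, the map $t\mapsto h(ty)/h(y)$ is a morphism of tori preserving $1$, hence a homomorphism. It is independent of $y$ by connectedness.

Suppose $h$ is finite and surjective. Then $\ker h_T$ is finite and $h_A$ is onto. The preimage of a fibre of $Y'\to A'$ is affine, and it is a $T$-torsor over a fibre of $h_A$. That fibre is therefore affine, hence finite. By dimension, $h_T$ and $h_A$ are isogenies up to translation, and the assertions follow.

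(b) The group $\pi_1(Y)$ is an extension of $\pi_1(A)$ by $\pi_1(T)$. A subgroup of finite index thus defines isogenies $T_1\to T$ and $A_1\to A$. The corresponding cover is a holomorphic $T_1$-torsor over $A_1$. By GAGA, this torsor and its map to $Y$ are algebraic.

(c) The group commutes with $T$ and acts on $A$ by translations. The kernel of its action on $A$ lies in $T$. Divide by this kernel, then descend the torsor along the remaining free action on $A$. ∎

A *uniformization* is a quotient map $\Psi:Y\to Y/\Gamma=U$ such that $Y$ is an AT-variety, $U\subset\mathbb P^n$ is Zariski open, and $\Gamma$ is a finite group in which only the identity has trivial linear part. For $k$ divisible by $|\Gamma|$, the form $\omega^{\otimes k}$ descends to a rational $k$-canonical form $\eta$ on $\mathbb P^n$.

Given two uniformizations and a common $k$, call $h:\mathbb P^n\to\mathbb P^n$ *admissible* if $h^{-1}(U')=U$ and $h^*\eta'\approx\eta$.

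**Lemma 2.** *The map $h$ is admissible if and only if $h\Psi=\Psi'\varphi$ for a finite surjective $\varphi:Y\to Y'$. The lift $\varphi$ is unique up to $\Gamma'$. It satisfies $\varphi\gamma=\theta(\gamma)\varphi$ for an injective homomorphism $\theta:\Gamma\to\Gamma'$.*

*Proof.* If $\varphi$ exists, then $h:U\to U'$ is proper. So $U$ is closed and dense in $h^{-1}(U')$, and the two are equal. Lemma 1(a) gives $h^*\eta'\approx\eta$.

Conversely, let $X$ be the normalization of an $n$-dimensional component of $Y\times_{U'}Y'$, with projections $q,q'$. Let $D\subset X$ be a prime divisor with image $D_0\subset U'$. Let $e,e'$ be the ramification indices of $h\Psi$ along $q(D)$ and of $\Psi'$ along $q'(D)$. The pullbacks of $\eta'$ to $Y$ and $Y'$ have no zeros or poles, so
$$e(\operatorname{ord}_{D_0}\eta'+k)=k=e'(\operatorname{ord}_{D_0}\eta'+k).$$
Thus $e=e'$. By Abhyankar's lemma, $q$ and $q'$ are unramified along $D$. By purity of the branch locus they are étale, so $X$ is an AT-variety.

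The cover $q$ is Galois, and its group embeds in $\Gamma'$ compatibly with $q'$. Its elements have trivial linear part on $X$, because they preserve $q$. Hence they have trivial linear part on $Y'$, and so are trivial. Thus $q$ is an isomorphism, and we take $\varphi=q'q^{-1}$.

Uniqueness up to $\Gamma'$ follows from the irreducibility of $Y$, and it gives $\theta$. The linear parts of $\gamma$ and $\theta(\gamma)$ are conjugate, so $\theta$ is injective. ∎

We shall use one remark twice. If $\deg f\geq2$, a rational function $r$ on $\mathbb P^n$ with $r\circ f\approx r$ is constant, as one sees from the degree of its polar divisor.

**Lemma 3.** *Let $f$, of degree $d\ge2$, be an admissible self-map of a uniformization. Then every endomorphism commuting with $f$ is admissible. If $f'$ is an admissible self-map of a second uniformization, then every conjugacy from $f$ to $f'$ is admissible.*

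*Proof.* By the remark, $\eta$ is, up to a constant, the only nonzero rational $k$-canonical form with $f^*\eta\approx\eta$.

Next we show that $\partial=\mathbb P^n\setminus U$ is the largest proper closed set $X$ with $f^{-1}(X)=X$. Suppose such an $X$ meets $U$. An étale lift $\varphi$ of $f$ permutes the top-dimensional components of $\Psi^{-1}(X)$. After passing to an iterate, one such component $X_1$ satisfies $\varphi^{-1}(X_1)=X_1$. Then $\varphi|_{X_1}$ has topological degree $d^n$. But it is semiconjugate, by a finite map, to $f|_{\Psi(X_1)}$, which has topological degree $d^{\dim X_1}<d^n$. This is a contradiction.

These two characterizations prove the statement on conjugacies. If $h$ commutes with $f$, they give $h^*\eta\approx\eta$ and $h^{-1}(\partial)\subset\partial$. The decreasing sequence of closed sets $h^{-j}(\partial)$ stabilizes. Since $h$ is onto, $h^{-1}(\partial)=\partial$. ∎

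The next result is the analogue of [Mi, Theorem 3.1].

**Proposition 4.** *Every exceptional map $f$ is an admissible self-map of a uniformization, with the same open set $U$ as in the definition.*

*Proof.* By Lemma 3 it suffices to treat an iterate of $f$. So assume $f\Psi=\Psi\varphi$. As in Lemma 2, $f^{-1}(U)=U$.

On each $n$-dimensional component $X$ of $Y\times_UY$, consider the rational function $r_X=\mathrm{pr}_1^*\omega/\mathrm{pr}_2^*\omega$. The map $\varphi\times\varphi$ sends $X$ onto such a component $X'$, and it pulls $r_{X'}$ back to $r_X$.

Suppose $X$ has period $j$. Applying $(\varphi\times\varphi)^{j*}$ to the minimal polynomial of $r_X$ over $\mathbb C(U)$ shows that its coefficients are $f^j$-invariant, hence constant. So $r_X$ is constant. Every $X$ is preperiodic, so every $r_X$ is constant.

Let $Y_1\xrightarrow{q}Y\to U$ be the normal Galois closure, with group $\Gamma_1$, and put $H=\operatorname{Gal}(Y_1/Y)$. Applying the above to the image of $(q,q\gamma)$ gives $\gamma^*q^*\omega\approx q^*\omega$ for all $\gamma\in\Gamma_1$. So the ramification divisor of $q$ is $\Gamma_1$-invariant.

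Let $I_D$ be the inertia group of a prime divisor $D\subset Y_1$. We have shown that $|I_D\cap\gamma H\gamma^{-1}|$ is independent of $\gamma$. Since $I_D$ is cyclic, these subgroups coincide. They therefore lie in $\bigcap_\gamma\gamma H\gamma^{-1}=1$. By purity $q$ is étale, so $Y_1$ is an AT-variety.

Dividing $Y_1$ by the elements of $\Gamma_1$ with trivial linear part gives a uniformization. Its form $\eta$ satisfies $\Psi^*\eta\approx\omega^{\otimes k}$, as one checks on $Y_1$. Hence $f^*\eta\approx\eta$. ∎

## 3. Proof of Theorem A

We use the following published result.

**Classification of smooth quotients.** *Let a finite group $G$ act faithfully and without translations on an abelian variety $A$, with $A/G\cong\mathbb P^n$. Then, for a suitable origin, $(A,G)$ is isomorphic to a block.*

Indeed, $\mathbb P^n$ is simply connected, so $G$ is generated by elements that have fixed points. By [AL2, Theorem 1.1], $G$ then fixes a point. The list is [AL1, Theorem 1.1] for $n\ge3$ and [ALQ, Theorem 1.1] for $n=2$. We write the extra pair $\mathsf Q$ in the coordinates of [KTY, Theorem 1]. The case $n=1$ is classical.

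**Lemma 5.** *Let $(A,G)$ and $(A',G')$ be blocks. Let $\varphi:A\to A'$ be finite and surjective, with $\varphi\gamma=\theta(\gamma)\varphi$ for an isomorphism $\theta:G\to G'$. Then the blocks have the same type, and up to $G'$ the map $\varphi$ is one of the maps (1)–(4) of §1.2. Conversely, those maps descend to the quotients, with the stated degrees.*

*Proof.* For fixed $n$, the group orders $m^nn!$, $(n+1)!$ and $16$ of the types that occur are distinct. So the types agree.

Write $\varphi=\alpha+\beta$ with $\alpha$ linear. The equivariance says exactly that $\alpha G\alpha^{-1}=G'$ and $\beta\in(A')^{G'}$. In types $\mathsf A$ and $\mathsf B$, the fixed points are the points $(b,\dots,b)$ with $b$ as in §1.2. It remains to find $\alpha$. It normalizes the reflection group, so it permutes the orbits of reflecting hyperplanes.

*Type $\mathsf A_n$.* The automorphism $\theta$ of $S_{n+1}$ preserves transpositions, so it is inner. By Schur's lemma, $\alpha$ is a scalar $a$ up to $G'$. The lattice condition is $a\Lambda\subset\Lambda'$. This is (2).

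*Type $\mathsf B_{n,m}$.* The case $n=1$ is clear. For $n\geq2$ there are two orbits: the $n$ hyperplanes $z_k=0$, and the $mn(n-1)/2$ hyperplanes $z_k=\zeta z_l$ with $\zeta\in\mu_m$.

If $\alpha$ preserves both orbits, it is a monomial matrix whose nonzero entries have ratios in $\mu_m$. It is then scalar up to $G'$, which gives (1). The orbits have the same size only when $m=n=2$. In that case $(u,v)\mapsto(u+v,u-v)$ normalizes $G$ and exchanges them. Its multiple by $a$ maps $\Lambda^2$ into $(\Lambda')^2$ exactly when $a\Lambda\subset\Lambda'$. This gives (3).

*Type $\mathsf Q$.* The orbits are the three pairs of lines $\{uv=0\}$, $\{u=\pm v\}$ and $\{u=\pm\mathrm iv\}$. We have
$$\Lambda_{\mathsf Q}=\{(u,v):u,v\in(1+\mathrm i)^{-1}\mathbb Z[\mathrm i],\ u-v\in\mathbb Z[\mathrm i]\}.$$
The unitary matrices $\kappa,\rho$ preserve this lattice and permute the six lines, so they normalize $G$. They induce the transpositions $(2\,3)$ and $(1\,2)$ of the three pairs.

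So we may assume that $\alpha$ preserves each pair. Then $\alpha$ is monomial, with entries of ratio $\pm1$. Up to $G$ it is a scalar $a$, and $a\Lambda_{\mathsf Q}\subset\Lambda_{\mathsf Q}$ means $a\in\mathbb Z[\mathrm i]$. This is (4).

In every case the induced map has the same topological degree as $\varphi$, which gives the stated degrees. ∎

*Proof of Theorem A.* By Proposition 4, a Lattès map is admissible for a uniformization with $U=\mathbb P^n$. Then $Y$ is an abelian variety and $\Gamma$ contains no translations, so $(Y,\Gamma)$ is a block. Lemmas 2 and 5 now give the first assertion.

By Lemma 3, a conjugacy between block self-maps of degree $d\geq 2$ is admissible, and so is its inverse. By Lemmas 2 and 5 it is a block map of degree one. Conjugacy thus preserves the type. It also preserves the property of exchanging the two orbits of hyperplanes in type $\mathsf B_{2,2}$. So the four families are disjoint.

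Recall that two lifts induce the same map exactly when they differ by an element of $G$. We treat the families in turn.

(1) By the case $n=1$, these maps are the $\operatorname{Sym}^nh$ with $h$ Lattès. A conjugacy is the symmetric power of a Möbius map, and $\operatorname{Sym}^nh$ determines $h$.

(2) The group $S_{n+1}$ contains no nontrivial scalar, so the map determines $(a,b)$. A conjugacy comes from $z\mapsto\varepsilon z+t$, with $\varepsilon:E\to E'$ an isomorphism and $t\in E'[n+1]$. It replaces $b$ by $\varepsilon b+(1-a)t$.

(3) The map determines $(\pm a,b)$. Conjugating by the translation $(t,t)$, with $t\in E[2]$, replaces $b$ by $b+t$. So exactly the isomorphism class of $(E,\pm a)$ remains.

(4) Since $\mathrm i\in G$, the group $A^G$ is contained in $(1+\mathrm i)^{-1}\Lambda_{\mathsf Q}/\Lambda_{\mathsf Q}\cong\mathbb F_2^2$. This space has basis $b_1=(\frac1{1+\mathrm i},0)$, $b_2=(\frac12,\frac12)$. The generators of $G$ fix both, so equality holds.

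The matrix $\kappa$ fixes $b_1$ and sends $b_2$ to $b_1+b_2$, while $\rho$ exchanges $b_1$ and $b_2$. By the proof of Lemma 5, $\langle G,\kappa,\rho\rangle/G\cong S_3$. So the block maps of degree one form the group $\mathbb F_2^2\rtimes \mathrm{GL}_2(\mathbb F_2)\cong S_4$.

Let $f_a$ be induced by the scalar $a$. Every map in the family is $\sigma f_a$, with $\sigma\in S_4$ unique and $a$ unique up to units. For $\tau=(t,w)\in S_4$ we have $f_a\tau=\tau_af_a$, where $\tau_a=(at,w)$. Conjugation by $\tau$ therefore replaces $\sigma$ by $\tau\sigma\tau_a^{-1}$.

If $d$ is odd, then $at=t$, and the orbits are the conjugacy classes of $S_4$. If $d$ is even, then $at=0$, and the orbits correspond to the conjugacy classes of $S_3$. ∎

## 4. The standard uniformization of a model

For $i\in I$, let $s_i$ be the involution of $(\mathbb C^*)^K$ given by
$$s_i:\quad y_i\mapsto y_{i^-}y_{i^+}/y_i,\qquad y_j\mapsto y_j\quad(j\ne i).\tag{4.1}$$
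It exchanges two consecutive $t_k$ on a chain, or inverts $t_m$ at the tip of a leg. So the group $W$ generated by the $s_i$ is a product of symmetric groups and groups of signed permutations.

The coordinate $x_j$ is the sum of the distinct $W$-conjugates of $y_j$. By the fundamental theorem on symmetric polynomials, $\psi$ is the quotient by $W$, with image $\{x_v\ne0\text{ for all }v\in J\}$.

For each block put $\widehat A_j=A_j\times_{P_j}(V_j\setminus0)$, which is a $\mathbb C^*$-torsor over $A_j$. Set
$$\widehat Y_{\rm st}=(\mathbb C^*)^K\times\prod_j\widehat A_j,\qquad\Gamma_{\rm st}=W\times\prod_jG_j .$$
The quotient $\widehat Y_{\rm st}/\Gamma_{\rm st}$ is the open cone in $V$ on which all vertex coordinates and all block components are nonzero. Dividing by scalars gives the *standard uniformization* of an open subset of $\mathbb P(V)$.

A symmetry lifts to $y'_j=c_jy_{\pi(j)}$, because the conditions $c_i^2=c_{i^-}c_{i^+}$ make this map compatible with (4.1). The maps $\Phi_d$ and $F_j$ lift by construction. Hence **standard maps are admissible, and standard self-maps of degree at least two are exceptional.**

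## 5. The structure theorem

**Theorem 6.** *A uniformization that has an admissible self-map $f$ of degree $d\ge2$ is isomorphic, by a linear change of coordinates on $\mathbb P^n$, to the standard uniformization of a model.*

We first pass to cones. Put $N=n+1$. Let $\widehat U\subset\mathbb C^N\setminus0$ be the cone over $U$, and let $\widehat Y=Y\times_U\widehat U$.

Every line bundle on $Y$ comes from $A$, since $Y$ is open in a vector bundle over $A$. So $\widehat Y$ is again an AT-variety over $A$. In this section $T$, $M$ and $\omega$ refer to $\widehat Y$. The scalars form a subgroup $\mathbb C^*\subset T$, and restriction to it gives a $\Gamma$-invariant homomorphism $\deg:M\to\mathbb Z$.

Let $R$ be the polynomial ring $\mathcal O(\mathbb C^N)$. Let $B$ be its integral closure in $\mathbb C(\widehat Y)$, and let $Z=\operatorname{Spec}B$. Then $B^\Gamma=R$, and $\widehat Y$ is the preimage of $\widehat U$ in $Z$.

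A homogeneous lift $F$ of $f$ lifts to a finite surjective self-map $\varphi$ of $\widehat Y$. This extends to a finite self-map of $Z$ with $\varphi^{-1}(\widehat Y)=\widehat Y$.

### Step 1. The boundary is toric

The map $\varphi$ permutes the prime divisors in $Z\setminus\widehat Y$. Choose an iterate $\varphi^k$ that fixes each of them, and let $D$ be one.

The image of $D$ in $\mathbb C^N$ is defined by an irreducible homogeneous polynomial $\delta$, and it is totally invariant under $F^k$. Hence $\delta\circ F^k\approx \delta^{d^k}$, and $\varphi^k$ has ramification index $d^k$ along $D$. Since $\varphi^*\omega\approx\omega$, we get $\operatorname{ord}_D\omega+1=d^k(\operatorname{ord}_D\omega+1)$. Thus
$$\operatorname{ord}_D\omega=-1.$$

Choose an affine open set $A_0\subset A$ that meets the centre of $\operatorname{ord}_D$ on $A$ and trivializes the torsor. Choose a basis of $M$ so that the fibre coordinates satisfy $\operatorname{ord}_Dz_1\ge0$ and $\operatorname{ord}_Dz_2=\dots=\operatorname{ord}_Dz_r=0$.

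Then $\operatorname{ord}_D$ has a centre $X$ on the smooth variety $A_0\times\mathbb C\times(\mathbb C^*)^{r-1}$. On this variety $z_1\omega$ is regular and nowhere zero. As $\omega$ has a pole along $D$, we must have $X\subset\{z_1=0\}$.

Suppose $X$ has codimension at least two. At its generic point take étale coordinates $z_1,w_2,\dots,w_N$ with $w_2$ vanishing on $X$. Then
$$\omega=(\text{unit})\cdot w_2\cdot\frac{dz_1}{z_1}\wedge\frac{dw_2}{w_2}\wedge dw_3\wedge\dots\wedge dw_N .$$
A wedge product of logarithmic forms has at most a simple pole along $D$. So $\operatorname{ord}_D\omega\ge0$, a contradiction.

Hence $\operatorname{ord}_D$ is the order of vanishing along $z_1=0$. That is, there is a nonzero $u_D\in M^*$ such that, for weight decompositions,
$$\operatorname{ord}_D\Big(\sum h_\chi\Big)=\min\{u_D(\chi):h_\chi\ne0\}.$$
Since $Z$ is normal,
$$B=\bigoplus_{\chi\in\Delta\cap M}H^0(A,L_\chi),\qquad \Delta=\{\chi\in M_{\mathbb R}:u_D(\chi)\ge0\text{ for all }D\}.\tag{5.1}$$

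Write $B_\chi$ for the weight spaces. Let $\Sigma\subset\Delta$ be the rational polyhedral cone spanned by the weights that occur in $B$. Both $\Sigma$ and $\Delta$ are $\Gamma$-stable.

### Step 2. The group splits

Since $Z/\Gamma=\mathbb C^N$ is smooth and simply connected, purity shows that $\Gamma$ is generated by the inertia groups of prime divisors of $Z$.

A boundary divisor $D$ has trivial inertia. Indeed, its residue field is $\mathbb C(A)(z_2,\dots,z_r)$. So an inertia element acts trivially on $A$ and on $\ker u_D$, and it preserves $u_D$. Having finite order, it has trivial linear part.

Now let $\gamma\ne1$ fix pointwise a divisor of $\widehat Y$. Its differential at a point of that divisor has exactly one eigenvalue different from $1$. The eigenvalues are those on $\operatorname{Lie}T$ together with those on $\operatorname{Lie}A$. So either $\gamma$ is trivial on $\operatorname{Lie}A$ and is a reflection of $M$, or $\gamma$ is trivial on $M$.

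Let $W$ and $G$ be the kernels of the actions of $\Gamma$ on $\operatorname{Lie}A$ and on $M$ respectively. They are normal, intersect trivially and generate $\Gamma$. Hence
$$\Gamma=W\times G,$$
and $W$ is generated by the inertia elements of the first kind. These act on $A$ as translations with a fixed point. So $W$ acts trivially on $A$, and faithfully on $M_{\mathbb R}$ as a finite reflection group.

Every reflection in $W$ is conjugate to one of these generators [Hu, §1.14]. Hence every reflection has a fixed point in $\widehat Y$.

Choose a closed chamber $\mathcal C$ with simple reflections $s_i$, $i\in I$. Write
$$s_i\chi=\chi-\langle\chi,\alpha_i^\vee\rangle\alpha_i,$$
where $\alpha_i^\vee\in M^*$ is primitive and nonnegative on $\mathcal C$. Then $\alpha_i\in M$ and $\deg\alpha_i=0$.

We use the following standard facts [Hu, Chapter 1]. The matrix $(\langle\alpha_i,\alpha_j^\vee\rangle)$ is nonsingular. Its off-diagonal entries are nonpositive, and its zero entries are placed symmetrically. For $\chi\in\mathcal C$ and $w\in W$, the vector $\chi-w\chi$ is a nonnegative combination of the $\alpha_i$.

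### Step 3. The dominant part is a polynomial ring

We claim that
$$R^+=\bigoplus_{\chi\in\mathcal C\cap M}B_\chi^G$$
is isomorphic to $R$ as an algebra graded by $\deg$. We adapt the construction of Farkas and Lorenz for multiplicative invariants [Lo]; see [CGS] for toric varieties.

Let $h\neq0$ be a rational function of weight $\chi$. Since $W$ acts trivially on $\mathbb C(A)$, the ratio $s_i(h)/h$ depends only on $\chi$, and it is multiplicative in $\chi$. It is $G$-invariant, because $G$ preserves weights and commutes with $s_i$. Taking for $h$ local generators of $L_\chi$ shows that it is a unit on $\widehat Y$.

If $\langle\chi,\alpha_i^\vee\rangle=0$, this unit has weight zero and so is constant. Evaluating at a fixed point of $s_i$ shows that it equals $1$. Hence there is a $G$-invariant unit $\xi_i$ of weight $\alpha_i$ such that, for all $\chi$,
$$s_i(h)=h\,\xi_i^{-\langle\chi,\alpha_i^\vee\rangle}.\tag{5.2}$$
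For $\beta=\sum n_i\alpha_i$ with $n_i\in\mathbb Z$, put $\xi^\beta=\prod\xi_i^{n_i}$. Then $w(h)=h\,\xi^{w\chi-\chi}$ for all $w\in W$.

Choose $\varpi_i\in M_{\mathbb Q}$ with $\langle\varpi_i,\alpha_j^\vee\rangle=\delta_{ij}$. Each $w\varpi_i-\varpi_i$ is an integral combination of the $\alpha_j$, so we may put
$$m_i=\sum_{\lambda\in W\varpi_i}\xi^{\lambda-\varpi_i}.$$
Then $s_j(m_i)=m_i\xi_j^{\delta_{ij}}$. For $h\in R^+_\chi$ define
$$\Theta(h)=h\prod_im_i^{\langle\chi,\alpha_i^\vee\rangle}.$$
By (5.2), this gives a degree-preserving algebra homomorphism $\Theta:R^+\to\mathcal O(\widehat Y)^\Gamma$.

Order weights by $\lambda\le\chi$ if $\chi-\lambda\in\sum\mathbb Z_{\geq0}\alpha_i$. Then $\Theta(h)$ is $h$ plus terms of lower weight.

We check that $\Theta(h)\in B$. Let $\lambda$ be a weight of $\Theta(h)$, and let $u=u_D$. Choose $w\in W$ such that $wu$ is nonpositive on all the $\alpha_i$. Since $w\lambda$ is also a weight of $\Theta(h)$, and $\Delta$ is $W$-stable,
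$$u(\lambda)=(wu)(w\lambda)\ge(wu)(\chi)\ge0 .$$
By (5.1), $\Theta(h)\in B^\Gamma=R$.

Looking at a maximal weight shows that $\Theta$ is injective. For surjectivity, let $b\in R$ be homogeneous for $\deg$. Its set of weights is $W$-stable, so any maximal weight $\chi$ lies in $\mathcal C$. Subtract $\Theta(b_\chi)$ and repeat. The process terminates, since $B$ is finite-dimensional in each degree. This proves the claim.

Thus $R^+$ is a polynomial ring in $N$ variables of degree one. We choose these variables to be weight vectors.

### Step 4. The distinct weights of the variables form a basis of $M$

The torus $T$ acts faithfully on $Z/G$. Indeed, an element acting trivially would belong to $G$ and have trivial linear part. So the weights of $B^G$ generate $M$, and $\Sigma$ has full dimension.

Taking norms under $G$ shows that the weights of the variables span the cone $\Sigma^+=\Sigma\cap\mathcal C$. This cone has full dimension, because $\Sigma$ is $W$-stable.

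Fix a weight $\chi$ of $R^+$ in the interior of $\mathcal C$. For every weight $\lambda$ of $B^G$, the sum $\lambda+k\chi$ is a weight of $R^+$ when $k$ is large. Hence the weights of the variables generate $M$.

All variables have degree one, so each extremal ray of $\Sigma^+$ contains exactly one of their weights. Call these extremal weights $e_1,\dots,e_s$, and put $H_j=R^+_{e_j}$. By extremality and (5.1),
$$H^0(A,L_{ke_j})^G=\operatorname{Sym}^kH_j .$$

On an abelian variety, twice an effective divisor is base point free. So for each $G$-orbit in $A$ there is a section of $L_{2e_j}$ that vanishes at no point of that orbit. Its norm lies in $\operatorname{Sym}^{2|G|}H_j$. Therefore **$H_j$ is base point free on $A$.**

This has the following consequence.

$(*)$ *If $\chi=\sum_{j\in S}a_je_j$ with positive integers $a_j$, then every element of $R^+_\chi$ is a polynomial in the variables of weights $e_j$, $j\in S$.*

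Indeed, the product of the spaces $\operatorname{Sym}^{a_j}H_j$, $j\in S$, is a base point free subspace of $H^0(A,L_\chi)$. The section ring of a line bundle on a projective variety is finite over the subalgebra generated by such a subspace. So each element of $R_\chi^+$ is integral over the ring generated by the indicated variables. That ring is algebraically closed in the polynomial ring $R^+$, which proves $(*)$.

Apply $(*)$ to a suitable power of any variable. It shows that the weight of that variable is one of the $e_j$.

A linear relation among the $e_j$ would read $\sum_Sa_je_j=\sum_{S'}b_je_j$, with positive integer coefficients and with $S,S'$ disjoint and nonempty. A monomial corresponding to the right side would contradict $(*)$. So $s=r$, and $e_1,\dots,e_r$ is a basis of $M$. In particular,
$$R^+=\bigotimes_j\operatorname{Sym}H_j.$$

### Step 5. The quotient of the base

The field $\mathbb C(A)=\operatorname{Frac}(B)^T$ is generated by finitely many ratios of weight vectors of equal weight. Over a common denominator, they are ratios of elements of a single space $B_{\chi_0}$. So $L_{\chi_0}$ is big, hence ample.

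Every $L_\chi$ with $\chi\in\Sigma\cap M$ has an effective multiple and so is nef. The point $e=\sum e_j$ is interior to $\Sigma$. Thus $ke-\chi_0\in\Sigma$ for large $k$, and $L_e$ is ample.

The invariant section ring of $L_e$ is $\bigoplus_k\bigotimes_j\operatorname{Sym}^kH_j$. Therefore the morphism
$$q=(q_j):A\to\prod_jP_j,\qquad P_j=\mathbb P(H_j^*),$$
is the quotient by $G$. Moreover $L_{\sum c_je_j}=q^*\mathcal O(c_1,\dots,c_r)$.

Let $K=\{j:\dim H_j=1\}$. Since $q$ is finite and surjective,
$$L_{\sum c_je_j}\text{ is numerically trivial}\iff c_j=0\text{ for all }j\notin K.\tag{5.3}$$
For $j\in K$, let $y_j$ span $H_j$. It is a unit on $\widehat Y$, because $H_j$ is base point free.

### Step 6. The graph

Averaging over $W$ gives a $W$-fixed point in the interior of $\Sigma$. Near that point $\Sigma^+$ coincides with $\mathcal C$. So each wall of $\mathcal C$ supports a facet of $\Sigma^+=\sum\mathbb R_{\ge0}e_j$.

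Since $\alpha_i^\vee$ is primitive, we may regard $I$ as a subset of $\{1,\dots,r\}$, with $\alpha_i^\vee=e_i^*$ in the dual basis. Then
$$\alpha_i=2e_i-\sum_{j\ne i}a_{ij}e_j,\qquad a_{ij}\in\mathbb Z.$$

For $j\in I$ we have $a_{ij}\ge0$ by Step 2. For $j\notin I$, the facet $e_j^*=0$ of $\Sigma^+$ lies in a facet of $\Sigma$, so $e_j^*\ge0$ on $\Sigma$. Applying this to $s_ie_i=e_i-\alpha_i$ again gives $a_{ij}\ge0$.

Finally, $\deg\alpha_i=0$ gives $\sum_ja_{ij}=2$. Thus
$$\alpha_i=2e_i-e_{i^-}-e_{i^+}$$
for two indices $i^\pm\ne i$, which may be equal. The unit $\xi_i$ trivializes $L_{\alpha_i}$, so $i,i^-,i^+\in K$ by (5.3). Put $J=K\setminus I$.

Join $i,j\in I$ when $a_{ij}\ne0$. This relation is symmetric, and each index is joined to at most two others. Each connected component $S$ has a member with a neighbour in $J$. Otherwise the $|S|$ independent vectors $\alpha_i$, $i\in S$, would lie in the degree zero part of $\bigoplus_{i\in S}\mathbb Re_i$, which has dimension $|S|-1$.

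So $S$ is a path, and there are two cases.

* Suppose $|S|\ge2$. At each end, the remaining neighbour either lies in $J$ or repeats the adjacent node of the path. If both ends lead to $J$, we get an edge of length $|S|+1$. Otherwise we get a leg of length $|S|$.
* Suppose $S=\{i\}$. Then $i^\pm\in J$. We get an edge of length two if they differ, and a leg of length one if they agree.

So $K$ is the set of nodes of a graph as in §1.3.

Units of equal weight are proportional, so $\xi_i\approx y_i^2/(y_{i^-}y_{i^+})$. The matrix $(\langle\alpha_i,\alpha_j^\vee\rangle)$ is nonsingular, so we can rescale the $y_i$, $i\in I$, to make all the constants equal to $1$. Then (5.2) becomes (4.1).

For $j\in K$, the linear form $x_j=\Theta(y_j)$ is the sum of the distinct $W$-conjugates of $y_j$. Hence $x=\psi(y)$. For $j\notin K$, the map $\Theta$ is the identity on $H_j$. With $V_j=H_j^*$, we obtain a linear identification
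$$\mathbb C^N=V=\mathbb C^K\oplus\bigoplus_{j\notin K}V_j .$$

### Step 7. The blocks

For $j\notin K$, the Stein factorization of $q_j$ is $A\to\widetilde A_j\to P_j$, where $\widetilde A_j$ is a quotient abelian variety on which $G$ acts. The field $\mathbb C(P_j)$ is algebraically closed in $\mathbb C(A)^G=\mathbb C(\prod P_l)$. So $\widetilde A_j/G=P_j$.

Divide $\widetilde A_j$ by the translations in the image of $G$. By the classification of smooth quotients, we obtain a block $(A_j,G_j)$ with quotient $P_j$. We now have a model.

The units $y_j$, the maps $A\to A_j$, and the maps $\widehat Y\to V_j\setminus0$ given by $H_j$ define a morphism $\nu:\widehat Y\to\widehat Y_{\rm st}$ over $V$. It is an isomorphism on tori, because the $e_j$ form a basis of $M$. It is an isogeny up to translation on the bases, because $q$ is finite and surjective. So $\nu$ is finite and surjective, and it commutes with scalars.

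The identity of $\mathbb P(V)$ is therefore admissible from our uniformization to the standard one. By the definition of admissibility, it is also admissible in the other direction. Lemma 2 gives $|\Gamma|=|\Gamma_{\rm st}|$. Hence $\nu$ has degree one and is an isomorphism. This proves Theorem 6. ∎

## 6. Proofs of Theorem B and Corollary C

**Proposition 7.** *An admissible map between two standard uniformizations with $|\Gamma|=|\Gamma'|$ is standard.*

*Proof.* Every model has a standard self-map of degree $4$, built from $\Phi_4$ and multiplication by $2$ on each block. So §5 applies to both uniformizations.

The weights $e_j$ of the functions $y_j$ and of the linear forms on the blocks form a basis of $M$. Take for $\mathcal C$ the usual chamber $\{e_i^*\ge0,\ i\in I\}$ of the group generated by (4.1). The $e_j$ are weights of degree one of $R^+$. So they are the basis found in Step 4, and $\Sigma\cap\mathcal C=\sum\mathbb R_{\ge0}e_j$. The same holds for the second model.

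Let $F:V\to V'$ be a homogeneous lift of the given map, of degree $d\geq 1$. By Lemma 2 it lifts to $\varphi:\widehat Y\to\widehat Y'$, and $\theta$ is bijective. Since $\theta$ conjugates linear parts, $\theta(W)=W'$ and $\theta(G)=G'$.

So $\varphi^*:M'_{\mathbb R}\to M_{\mathbb R}$ maps chambers to chambers. Composing $\varphi$ with an element of $W'$, we may assume that $\varphi^*\mathcal C'=\mathcal C$.

The ring $B$ is integral over $\varphi^*B'$, so $\varphi^*\Sigma'=\Sigma$. Hence $\varphi^*$ matches the extremal rays of $\Sigma'\cap\mathcal C'$ with those of $\Sigma\cap\mathcal C$. It multiplies degrees by $d$, so
$$\varphi^*e'_j=d\,e_{\pi(j)}$$
for a bijection $\pi$. Walls correspond to walls, so $\pi(I')=I$ and $\theta(s_{\pi(i)})=s'_i$. By (5.3), $\pi(K')=K$.

For $j\in K'$, comparing units of equal weight gives $\varphi^*y'_j=c_jy_{\pi(j)}^d$. Now pull back $y'_i$ by both sides of $\varphi s_{\pi(i)}=s'_i\varphi$. This shows that $\pi$ preserves pairs of neighbours and that $c_i^2=c_{i^-}c_{i^+}$. So the $\mathbb C^{K'}$-component of $F$ is a symmetry composed with $\Phi_d$.

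For $j\notin K'$, a linear form on $V'_j$ pulls back to an element of $B^G_{de_{\pi(j)}}=\operatorname{Sym}^dH_{\pi(j)}$. So the $V'_j$-component of $F$ is a homogeneous map $F_j:V_{\pi(j)}\to V'_j$. Since $F^{-1}(0)=0$, it induces a morphism $f_j:P_{\pi(j)}\to P'_j$.

The composite $A\xrightarrow{\varphi_A}A'\to A'_j\to P'_j$ factors through the projection $A\to A_{\pi(j)}$. That projection has connected fibres, and $A'_j\to P'_j$ is finite. So $f_j$ lifts to a map $\varphi_j:A_{\pi(j)}\to A'_j$, and $\varphi_A$ is the product of the $\varphi_j$.

It follows that each $\varphi_j$ is finite and surjective, and that $\theta(G_{\pi(j)})=G'_j$. By Lemma 5, $f_j$ is a block map. ∎

*Proof of Theorem B.* Standard self-maps of degree $d\geq2$ are exceptional by §4. Conversely, let $f$ be exceptional. By Proposition 4 and Theorem 6, $f$ is conjugate to an admissible self-map of a standard uniformization. That map is standard by Proposition 7. This proves (1).

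A conjugacy between standard self-maps of degree $d$ is admissible by Lemma 3, and so is its inverse. Hence $|\Gamma|=|\Gamma'|$ by Lemma 2, and Proposition 7 gives (2).

A commuting endomorphism is admissible by Lemma 3, so Proposition 7 gives (3). ∎

*Proof of Corollary C.* By [JSX, Theorem 1.5], stated in §1.1, both maps are exceptional. Apply Theorem B(1) to the first map and Theorem B(3) to the second.

Conversely, let a model be given. On the graph use the commuting maps $\Phi_4$ and $\Phi_9$. On each block take homogeneous lifts $F,F'$ of the maps induced by multiplication by $2$ and by $3$. Then $F\circ F'=c\,F'\circ F$ for some $c\in\mathbb C^*$. Replacing $F$ by $\lambda F$, where $\lambda^8=c$, makes the lifts commute. The direct sums are commuting standard maps of degrees $4$ and $9$. ∎

## References

[AL1] R. Auffarth, G. Lucchini Arteche, *Smooth quotients of abelian varieties by finite groups*, Ann. Sc. Norm. Super. Pisa (5) 21 (2020), 673–694.

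[AL2] R. Auffarth, G. Lucchini Arteche, *Smooth quotients of complex tori by finite groups* (with an appendix by S. Griffeth), Math. Z. 300 (2022), 1071–1091.

[ALQ] R. Auffarth, G. Lucchini Arteche, P. Quezada, *Smooth quotients of abelian surfaces by finite groups that fix the origin*, Cubo 24 (2022), 37–51.

[CGS] C. Crowley, T. Gong, C. Simpson, *Toric varieties modulo reflections*, arXiv:2410.14653.

[DS] T.-C. Dinh, N. Sibony, *Sur les endomorphismes holomorphes permutables de $\mathbb P^k$*, Math. Ann. 324 (2002), 33–70.

[GHK] T. Gauthier, B. Hutz, S. Kaschner, *Symmetrization of rational maps: arithmetic properties and families of Lattès maps of $\mathbb P^k$*, arXiv:1603.04887.

[Hu] J. E. Humphreys, *Reflection Groups and Coxeter Groups*, Cambridge University Press, 1990.

[HW] M. E. Hoffman, W. D. Withers, *Generalized Chebyshev polynomials associated with affine Weyl groups*, Trans. Amer. Math. Soc. 308 (1988), 91–104.

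[JSX] Z. Ji, J. Song, J. Xie, *Exceptional maps and abelian points in backward orbits*, arXiv:2609.24701.

[Ka] L. Kaufmann, *Commuting pairs of endomorphisms of $\mathbb P^2$*, arXiv:1509.06534.

[KTY] J. Kaneko, S. Tokunaga, M. Yoshida, *Complex crystallographic groups II*, J. Math. Soc. Japan 34 (1982), 595–605.

[Li] X. Li, *The fixed-point proportion of Lattès maps*, arXiv:2611.07816.

[Lo] M. Lorenz, *Multiplicative invariants and semigroup algebras*, arXiv:math/9901119.

[Mi] J. Milnor, *On Lattès maps*, in Dynamics on the Riemann Sphere, Eur. Math. Soc., 2006, 9–43.

[Ro] F. Rong, *Lattès maps on $\mathbf P^2$*, arXiv:0909.2472.

[Ve] A. P. Veselov, *Integrable mappings and Lie algebras*, Soviet Math. Dokl. 35 (1987), 211–213.
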